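# Global well-posedness of the cubic NLS on the line for non-decaying data at $L^2$ regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one-dimensional cubic nonlinear Schrödinger equation, focusing or defocusing, scalar or matrix valued, is globally well-posed in the modulation space $M^{\infty,2}$, and in every $M^{p,q}_s$ with $q\le2$ and $s\ge0$. This includes the focusing equation in $M^{\infty,1}$. For $p=\infty$ and $s=0$ the range of $q$ is optimal. In the focusing case we also prove polynomial bounds in time. The a priori estimate comes from the block Gauss–Borel factorization of Gram matrices of wave functions.

## 1. Introduction

Consider
$$
iu_t+u_{xx}+2\sigma uu^*u=0,\qquad u(0)=u_0,\qquad u(t,x)\in\mathbb C^{d\times d},\quad x\in\mathbb R, \tag{1}
$$
where $\sigma=1$ is focusing and $\sigma=-1$ is defocusing. The case $d=1$ is the cubic NLS. Matrices with one nonzero column give the Manakov system.

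Fix a real even $\chi\in C_c^\infty(-1,1)$ with $\sum_{k\in\mathbb Z}\chi(\cdot-k)=1$. Let $\square_k$ be the Fourier multiplier with symbol $\chi(\cdot-k)$, and put
$$
\|f\|_{M^{p,q}_s}=\big\|\langle k\rangle^s\|\square_kf\|_{L^p}\big\|_{\ell^q},\qquad M^{p,q}=M^{p,q}_0,\qquad \mathcal M=M^{\infty,2}.
$$
The space $\mathcal M$ contains every $M^{p,q}_s$ with $q\le2$ and $s\ge0$. It also contains $L^2(\mathbb R)$, all periodic $L^2_{\rm loc}$ functions of all periods, and the uniformly local Sobolev spaces $H^s_{\rm ul}$ with $s>1/2$. Its elements generally have infinite mass and may be unbounded.

### Previous results

The following results concern $d=1$. Global well-posedness in $L^2(\mathbb R)$ and $L^2(\mathbb T)$ is due to Tsutsumi [Ts] and Bourgain [Bo], and in $M^{2,q}$, $2\le q<\infty$, to Oh and Wang [OW]. Dodson, Soffer and Spencer [DSS] raised the questions of global existence and growth for bounded data, and proved polynomial bounds on the lattice. The best results on the line without decay are these.

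* Kotani, Wang, Xu and Zhang [KWXZ] proved, for both signs, global existence for $W^{5,\infty}$ data and global well-posedness in $M^{\infty,1}_5$. Their compactness argument gives no growth rate.
* Klaus [K2] proved global well-posedness of the defocusing equation in $M^{\infty,1}$. He explains that his argument does not cover the focusing sign.
* For $s=0$ and $p\ge4$, local well-posedness was known when $1/q\ge1-2/p$ [Sc, K1]. At $p=\infty$ this means $q=1$.
* In $L^2(\mathbb R)+L^2(\mathbb T)$, local solutions were constructed in [CHKP], where it is noted that $M^{\infty,2}$ is not covered by the existing theory. Klaus and Kunstmann [KK] proved a global result in $H^1(\mathbb R)+H^s(\mathbb T)$, $s>3/2$, for the defocusing sign.

### New results

**Theorem 1.** *Let $\sigma=\pm1$, $d\ge1$, and $E=M^{p,q}_s$ with $1\le p\le\infty$, $1\le q\le2$, $s\ge0$. For every $u_0\in E$, equation (1) has a unique global solution in the sense of Section 2, and $u\in C(\mathbb R;E)$. For every $T$ the solution map $E\to C([-T,T];E)$ is locally Lipschitz. If two data in $\mathcal M$ differ by an element of $L^2(\mathbb R)$, their solutions differ by an element of $C(\mathbb R;L^2(\mathbb R))$.*

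For $q=1$ these are the usual mild solutions. For $C_b^\infty$ data they are classical, so the flow on $\mathcal M$ is the unique continuous extension of the classical flow. The last assertion shows that $L^2(\mathbb R)+L^2(\mathbb T)$ is invariant for all time.

**Theorem 2.** *Let $\sigma=1$.*

*(a) There is $C=C(d,\|u_0\|_{\mathcal M})$ such that*
$$
\|u(t)\|_{\mathcal M}\le C(1+|t|)^2,\qquad \sup_y\frac1R\int_y^{y+R}|u(t,x)|^2dx\le C\quad\text{for all }R\ge(1+|t|)^2 .
$$

*(b) If $u_0\in M^{\infty,2}_1$, for instance if $u_0\in W^{2,\infty}$, then*
$$
\|u(t)\|_{L^\infty}\le C(d,\|u_0\|_{M^{\infty,2}_1})(1+|t|)^{13}.
$$

We do not claim that these exponents are sharp. For $\sigma=-1$ our bound depends on the sequence $\|\square_ku_0\|_\infty$ and not only on its $\ell^2$ norm.

**Optimality of $q\le2$.** Molinet [Mo] proved the following for $d=1$. If $f_n\rightharpoonup f$ in $L^2(\mathbb T)$ and the mean of $|f_n|^2-|f|^2$ tends to $\alpha$, then the solutions satisfy $u_n(t)\rightharpoonup e^{4i\sigma\alpha t}u(t)$. Take $f_n=1+n^{-1/2}\sum_{k=n+1}^{2n}e^{ikx}$. Then $\alpha=1$, while $f_n\to1$ in $M^{\infty,q}$ for every $q>2$. So the flow has no continuous extension to those spaces.

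### Method

Ariznabarreta and Mañas [AM] study the non-Abelian Ablowitz–Ladik lattice through the block Gauss–Borel factorization of a Gram (moment) matrix. The pivots are Schur complements, and both the Christoffel–Darboux formulas and the flows are expressed through them. A similar factorization appears below in the continuum, for Gram matrices of Jost solutions.

The first pivot gives a conservation law with a positive density. The second pivot has a sign. This sign yields a maximum principle in the spectral parameter, valid at every amplitude, which replaces the coercivity missing in the focusing case.

Other ingredients have precedents. Differences of conserved quantities at two spectral heights come from [KVZ], their combination with Galilean boosts from [OW], and microscopic conservation laws from [HKV]. The scalar defocusing form of our density, and large moving windows, appear in [K2]. The local theory combines time-Hölder norms in the interaction picture, as in [Gu], with one differentiation by parts, as in [GKO]. The notion of solution is modelled on [Ch].

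Throughout, $|\cdot|$ is the Hilbert–Schmidt norm, constants may depend on $d$, and $\|f\|_{\rm ul}=\sup_x\|f\|_{L^2(x,x+1)}$.

## 2. Local theory

Let $S(t)=e^{it\partial_x^2}$. By Galilean invariance, $S(t)$ is bounded on $L^p$ functions with spectrum in an interval of fixed length, uniformly in the position of the interval and locally uniformly in $t$.

For a compact time interval $I$ and $E=M^{p,q}_s$, put
$$
\|F\|_{(p)}=\sup_{t\in I}\|F(t)\|_p+|I|^{1/2}\sup_{t\ne t'}\frac{\|F(t)-F(t')\|_p}{|t-t'|^{1/2}},\qquad
\|v\|_{X_E(I)}=\big\|\langle k\rangle^s\|\square_kv\|_{(p)}\big\|_{\ell^q}.
$$
Then $X_E(I)$ is a Banach space embedded in $C(I;E)$. Define
$$
\mathcal N_\tau(f_1,f_2,f_3)=S(-\tau)\big[(S(\tau)f_1)(S(\tau)f_2)^*(S(\tau)f_3)\big],
$$
$$
\mathcal D(v_1,v_2,v_3)(t)=\sum_{k_1,k_2,k_3}\int_0^t\mathcal N_\tau\big(\square_{k_1}v_1(\tau),\square_{k_2}v_2(\tau),\square_{k_3}v_3(\tau)\big)\,d\tau .
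$$
The next two lemmas show that for $v_\alpha\in X_{\mathcal M}$ this series converges absolutely after any $\square_k$ is applied.

**Definition.** A *solution* of (1) is a function $u$ such that $v=S(-t)u$ belongs to $X_{\mathcal M}(I)$ for every compact subinterval $I$ of its time domain, and $v=u_0+2i\sigma\mathcal D(v,v,v)$.

This is Duhamel's formula. The notion is invariant under time translation and concatenation. It includes classical solutions with all derivatives bounded.

Let $\omega=|k_1-k_2||k_3-k_2|$ if both factors are at least $10$, and $\omega=1$ otherwise.

**Lemma 3.** *Let $I=[0,\delta]$ with $\delta\le1$, and let $F_\alpha(t)$ have spectrum in $[k_\alpha-1,k_\alpha+1]$. For each $\alpha\in\{1,2,3\}$,*
$$
\Big\|\int_0^t\mathcal N_\tau(F_1,F_2,F_3)\,d\tau\Big\|_{(p)}\lesssim\delta^{1/2}\omega^{-1/2}\|F_\alpha\|_{(p)}\prod_{\beta\ne\alpha}\|F_\beta\|_{(\infty)}.
$$

*Proof.* Normalize the three norms to $1$. It suffices to bound the $L^p$ norm of the integral over a subinterval of length $\ell$ by $C(\ell/\omega)^{1/2}$. On functions with these spectra, $\mathcal N_\tau$ has trilinear norm $O(1)$. This settles the case $\ell\le1/\omega$, and in particular the case $\omega=1$.

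Let $\ell>1/\omega$. The symbol of $\mathcal N_\tau$ is $e^{i\tau\Omega}$, where $\Omega=2(\xi_1-\xi_2)(\xi_3-\xi_2)$. On $\prod[k_\alpha-3,k_\alpha+3]$ the function $1/(i\Omega)$ and its derivatives are $O(1/\omega)$. So on $\prod[k_\alpha-2,k_\alpha+2]$ it equals $\widehat K$ for some $K$ with $\|K\|_{L^1(\mathbb R^3)}\lesssim1/\omega$. The operator
$$
\mathcal B_\tau(f_1,f_2,f_3)=\int K(y)\,\mathcal N_\tau\big(f_1(\cdot-y_1),f_2(\cdot+y_2),f_3(\cdot-y_3)\big)\,dy
$$
has norm $O(1/\omega)$ and satisfies $\partial_\tau\mathcal B_\tau=\mathcal N_\tau$. For Schwartz inputs this identity follows from the symbols. For bounded inputs, multiply by band-limited cutoffs tending to $1$ and use dominated convergence in the integrated identity.

Extend $F_\alpha$ by constants and mollify it in time at scale $1/\omega$. The error is $O((\delta\omega)^{-1/2})$, and the mollified function has derivative $O((\omega/\delta)^{1/2})$. Integration by parts bounds the integral by a constant times
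$$
\ell(\delta\omega)^{-1/2}+\omega^{-1}+\ell\omega^{-1}(\omega/\delta)^{1/2}\lesssim(\ell/\omega)^{1/2}.\qquad\blacksquare
$$

**Lemma 4.** *For nonnegative sequences put*
$$
\mathcal T(a,b,c)_k=\sum_{|k_1-k_2+k_3-k|\le4}\omega^{-1/2}a_{k_1}b_{k_2}c_{k_3}.
$$
*For $1\le q\le2$,*
$$
\|\mathcal T(a,b,c)\|_q\lesssim\|a\|_q\|b\|_2\|c\|_2+\|a\|_2\|b\|_q\|c\|_2+\|a\|_2\|b\|_2\|c\|_q .
$$

*Proof.* The terms with $|k_1-k_2|<10$ contribute at most $C\|a\|_2\|b\|_2\sum_{|k_3-k|\le13}c_{k_3}$. The terms with $|k_3-k_2|<10$ are symmetric. The rest is dominated by finitely many shifts of
$$
\mathcal T'_k=\sum_{l,n}\langle l\rangle^{-1/2}\langle n\rangle^{-1/2}a_{k+l}\,b_{k+l+n}\,c_{k+n}.
$$
We claim that $\|\mathcal T'\|_q\lesssim\|a\|_r\|b\|_r\|c\|_r$ when $3/r=1+1/q$. Since $\|a\|_r^3\le\|a\|_q\|a\|_2^2$, the claim and the arithmetic–geometric mean inequality give the lemma. By multilinear interpolation it suffices to treat $q=1$ and $q=2$. We use the discrete Hardy–Littlewood–Sobolev inequality (HLS).

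For $q=1$, let $\mathcal I$ be convolution with $\langle\cdot\rangle^{-1/2}$. Then $\|\mathcal T'\|_1\le\|b\|_{3/2}\|\mathcal Ia\|_6\|\mathcal Ic\|_6$, and $\mathcal I:\ell^{3/2}\to\ell^6$ is bounded.

For $q=2$, pair with a nonnegative $e\in\ell^2$. Put $F_n=\sum_k(a_kb_{k+n})^{4/3}$ and $F_n'=\sum_k(e_kc_{k+n})^{4/3}$. HLS at fixed $n$ gives
$$
\sum_ke_k\mathcal T_k'\lesssim\sum_n\langle n\rangle^{-1/2}(F_nF_n')^{3/4}.
$$
By Hölder's inequality, then HLS for the first factor and Young's inequality for the second,
$$
\sum_n\langle n\rangle^{-1/2}F_n^{3/2}\le\Big(\sum_n\langle n\rangle^{-2/3}F_n\Big)^{3/4}\Big(\sum_nF_n^3\Big)^{1/4}\lesssim\|a\|_2^2\|b\|_2^2 .
$$
The same estimate holds for $F'$, and Cauchy–Schwarz finishes the proof. ∎

**Proposition 5.** *Let $E$ be as in Theorem 1.*

1. *Data in $\mathcal M$ have solutions for $|t|\le c(1+\|u_0\|_{\mathcal M})^{-4}$, with Lipschitz dependence on balls. Solutions are unique.*
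2. *Suppose $\|u(t)\|_{\mathcal M}\le K$ on $[-T,T]$ and $\|u_0\|_E\le K'$. Then $S(-t)u$ is bounded in $X_E([-T,T])$ in terms of $E,T,K,K'$. Among such solutions, $u_0\mapsto S(-t)u$ is Lipschitz from $E$ to $X_E$. For $E=M^{\infty,2}_1$ we have $\|u(t)\|_E\le K'e^{C(1+T)(1+K)^4}$.*
3. *If the data of two solutions differ by an element of $L^2$, the solutions differ by a continuous $L^2$-valued function.*

*Proof.* Let $(E,E_0)$ be $(M^{\infty,q},\mathcal M)$ or $(M^{p,q}_s,M^{\infty,q})$. On $[0,\delta]$, Lemmas 3 and 4 give
$$
\|\mathcal D(v_1,v_2,v_3)\|_{X_E}\lesssim\delta^{1/2}\sum_\alpha\|v_\alpha\|_{X_E}\prod_{\beta\ne\alpha}\|v_\beta\|_{X_{E_0}}. \tag{2}
$$
For the second pair, place both the weight and the $L^p$ norm on the factor with the largest $|k_\alpha|$, and use $\ell^q\subset\ell^2$. Negative times are identical.

The contraction principle now gives part 1. Uniqueness follows from (2) on short intervals.

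If $\delta^{1/2}\|u_0\|_{E_0}^2$ is small, the Picard iterates converge in $X_{E_0}$. By (2) they are bounded by $2\|u_0\|_E$ in $X_E$, and by Fatou's lemma so is their limit. Iterating in time, first for the first pair and then for the second, gives the bounds in part 2. Since $X_E\subset X_{E_0}$, (2) also gives the Lipschitz estimate.

For part 3, note that $L^2=M^{2,2}$. The two lemmas bound $\|\mathcal D\|_{X_{L^2}}$ by $C\delta^{1/2}\|v_\alpha\|_{X_{L^2}}\prod_{\beta\ne\alpha}\|v_\beta\|_{X_{\mathcal M}}$ for any chosen $\alpha$. Hence the differences of the two sequences of Picard iterates stay bounded in $X_{L^2}$, and we conclude as before. ∎

## 3. Gram matrices and their pivots

In Sections 3–5, $u$ is a solution with Schwartz data. Such solutions are global and remain Schwartz. The standard proof uses only Strichartz estimates, mass conservation and persistence of weighted Sobolev regularity, and applies to every $d$.

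Write $z=\xi+i\eta$ with $\eta\neq0$. Equation (1) is the compatibility condition $U_t-V_x+[U,V]=0$ for
$$
U=\begin{pmatrix}0&-\sigma u^*\\ u&iz\end{pmatrix},\qquad
V=\begin{pmatrix}-i\sigma u^*u&\sigma(iu_x^*+zu^*)\\ iu_x-zu&i\sigma uu^*-iz^2\end{pmatrix}.
$$
Let $x_0=-\operatorname{sgn}(\eta)\infty$. Define the $2d\times d$ Jost solution $\psi=\binom{\psi_1}{\psi_2}$ by the Volterra equations
$$
\psi_1=1-\sigma\int_{x_0}^xu^*\psi_2\,dy,\qquad\psi_2=\int_{x_0}^xe^{iz(x-y)}u\psi_1\,dy .
$$
It is smooth in $(t,x)$, holomorphic in $z$, of rank $d$, and bounded in terms of $\|u(t)\|_1$. It satisfies $\psi_x=U\psi$. It also satisfies $\psi_t=V\psi$: the difference solves the $x$-equation and tends to $0$ at $x_0$, so it vanishes by Gronwall's inequality.

Put $J=\operatorname{diag}(1,\sigma)$, $Q=\operatorname{diag}(0,1)$ and $G(z',z)=\psi(z')^*J\psi(z)$. Direct differentiation gives the Christoffel–Darboux identities
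$$
\begin{aligned}
\partial_xG&=i\sigma(z-\bar z')\,\psi(z')^*Q\psi(z),\\
\partial_tG&=\sigma(z-\bar z')\,\psi(z')^*\begin{pmatrix}0&u^*\\-u&-i(z+\bar z')\end{pmatrix}\psi(z).
\end{aligned}\tag{3}
$$
Thus $a(z)=G(\bar z,z)$ is holomorphic and independent of $(t,x)$. The matrix $h(z)=G(z,z)$ satisfies $0<h\le1$ if $\sigma=1$, and $h\ge1$ if $\sigma=-1$.

For any $2d\times d$ matrix $\varphi$, the Gram matrix of $(\psi,\varphi)$ has the Gauss–Borel factorization
$$
\begin{pmatrix}h&\psi^*J\varphi\\ \varphi^*J\psi&\varphi^*J\varphi\end{pmatrix}
=\begin{pmatrix}1&0\\L^*&1\end{pmatrix}\begin{pmatrix}h&0\\0&\Sigma(\varphi)\end{pmatrix}\begin{pmatrix}1&L\\0&1\end{pmatrix},\qquad L=h^{-1}\psi^*J\varphi .
$$
Here $\Sigma(\varphi)=(\varphi-\psi L)^*J(\varphi-\psi L)$, and
$$
\sigma\,\Sigma(\varphi)\ge0. \tag{4}
$$
This is clear for $\sigma=1$. For $\sigma=-1$, the columns of $\varphi-\psi L$ are $J$-orthogonal to the maximal positive subspace spanned by $\psi$, so they lie in a negative subspace.

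Define
$$
H=-\sigma\log\det h\ge0,\qquad
\Pi=\psi h^{-1}\psi^*=:\begin{pmatrix}1-\sigma\varrho_1&w^*\\w&\varrho_2\end{pmatrix},
$$
$$
\rho=\operatorname{tr}\varrho_2\ge0,\qquad j=\operatorname{Im}\operatorname{tr}(u^*w).
$$
When $\eta>0$ and $a(z)$ is invertible, define also
$$
g(z)=\sigma\log\frac{\det h(z)\det h(\bar z)}{|\det a(z)|^2}.
$$

We apply (4) three times.

* With $\varphi=\binom10$, it gives $\varrho_1\ge0$.
* With $\varphi=\psi(\bar z)$, it gives $\sigma(h(\bar z)-ah(z)^{-1}a^*)\ge0$. Hence **$g\ge0$**.
* With $\varphi=\partial_z\psi$, we have $\partial_z\partial_{\bar z}\log\det h=\operatorname{tr}(h^{-1}\Sigma(\varphi))$. Hence **$H$ is superharmonic in $z$**.

From (3) we get $H_x=2\eta\rho$ and $H_t=4\eta(j-\xi\rho)$. Moreover,
$$
H(z)+H(\bar z)+g(z)=-\sigma\log|\det a(z)|^2 \tag{5}
$$
is independent of $(t,x)$. Therefore
$$
(\partial_t+2\xi\partial_x)\rho=2j_x,\qquad(\partial_t+2\xi\partial_x)g=-4\eta\,\big(j(z)-j(\bar z)\big). \tag{6}
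$$

The relations $\operatorname{tr}(\Pi J)=d$ and $\Pi J\Pi=\Pi$ give
$$
\operatorname{tr}\varrho_1=\rho,\qquad|w|^2=\rho-\sigma|\varrho_2|^2\le\rho+\rho^2. \tag{7}
$$
Differentiating $\Pi$ gives
$$
\Pi_x=U\Pi+\Pi U^*+2\sigma\eta\,\Pi Q\Pi, \tag{8}
$$
and in particular
$$
\begin{aligned}
\rho_x&=2\operatorname{Re}\operatorname{tr}(u^*w)-2\eta|w|^2,\\
w_x&=u+izw-\sigma(u\varrho_1+\varrho_2u)+2\sigma\eta\varrho_2w .
\end{aligned}\tag{9}
$$
Where $\psi_1$ is invertible, $m=\psi_2\psi_1^{-1}$ satisfies
$$
m_x=u+izm+\sigma mu^*m,\qquad w=m(1-\sigma\varrho_1),\qquad\varrho_2=m(1+\sigma m^*m)^{-1}m^*. \tag{10}
$$
If $\sigma=-1$, then $h>0$ shows that $m$ is defined everywhere and that $m^*m<1$.

**Lemma 6.** *There is $C_0=C_0(d)\ge1$ with the following property. Fix $t$, let $|\eta|\ge C_0(1+\|u\|_{\rm ul}^2)$, and put $m_0=(\partial_x-iz)^{-1}u$. Then $m$ is defined everywhere, and*
$$
|m|\le\tfrac14,\qquad\rho\sim|m|^2,\qquad\|m\|_{\rm ul}\sim\|m_0\|_{\rm ul},\qquad H\lesssim\|u\|_2^2 .
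$$
*If $\eta>0$, then $a(z)$ is invertible and $g(z)\lesssim|m(z)|^2+|m(\bar z)|^2$. Finally, $\eta^2\rho\to|u|^2$ uniformly in $x$ as $|\eta|\to\infty$ with $\xi$ fixed.*

*Proof.* Take $\eta>0$; the other case is symmetric. The matrix $\psi_1$ is invertible near $-\infty$. It stays invertible while $m$ is bounded, because $\psi_{1,x}=-\sigma u^*m\psi_1$. There,
$$
m(x)=m_0(x)+\sigma\int_0^\infty e^{izy}(mu^*m)(x-y)\,dy .
$$
We have $\int_0^\infty e^{-\eta y}|u(x-y)|\,dy\le\varepsilon:=C\eta^{-1/2}\|u\|_{\rm ul}$. For $C_0$ large, a continuity argument gives $|m|\le2\varepsilon\le1/4$ on $\mathbb R$. By Cauchy–Schwarz,
$$
|m-m_0|^2(x)\lesssim\varepsilon^2\|u\|_{\rm ul}^2\int_0^\infty e^{-\eta y}|m(x-y)|^2dy .
$$
Thus $\|m-m_0\|_{\rm ul}\lesssim\varepsilon^2\|m\|_{\rm ul}$, which proves the equivalence of norms.

The integral equation also gives $\|m\|_p\le2\|u\|_p/\eta$, and $\eta m\to u$ uniformly. By (10), $\rho=|m|^2(1+O(|m|^2))$. This proves the statements about $\rho$, and $H\le2\eta\int\rho\lesssim\|u\|_2^2$.

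Write $\tilde m=m(\bar z)$. Then $a=\psi_1(\bar z)^*(1+\sigma\tilde m^*m)\psi_1(z)$ is invertible, and
$$
g=\sigma\log\frac{\det(1+\sigma m^*m)\det(1+\sigma\tilde m^*\tilde m)}{|\det(1+\sigma\tilde m^*m)|^2}\lesssim|m|^2+|\tilde m|^2.\qquad\blacksquare
$$

We also need three linear estimates, valid for $|\eta|\ge1$:
$$
\|u\|_{\rm ul}\lesssim\|u\|_{\mathcal M},\qquad\|m_0\|_{\rm ul}^2\lesssim\sum_k\frac{\|\square_ku\|_\infty^2}{\langle\xi-k\rangle^2}, \tag{11}
$$
$$
\|\square_ku\|_\infty\lesssim|\eta|\,\|m_0\|_{\rm ul}\qquad\text{if }|\xi-k|\le1. \tag{12}
$$
For (11), multiply by a translate of a band-limited Schwartz bump and use almost orthogonality in $L^2$. On the support of $\chi(\cdot-k)$, the symbol of $(\partial_x-iz)^{-1}$ and its derivatives are $O(\langle\xi-k\rangle^{-1})$. For (12), the kernel of $\square_k(\partial_x-iz)$ is $O(|\eta|\langle x\rangle^{-2})$.

## 4. Estimates in large windows

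Fix $c\in\ell^2(\mathbb Z)$ and assume $\|\square_ku_0\|_\infty\le c_k$ for all $k$. Choose $\kappa=C(1+\|c\|_2^2)$ so that Lemma 6 applies **at time zero** whenever $|\eta|\ge\kappa$. From now on, implicit constants may depend on $d$ and an upper bound for $\|c\|_2$. They do not depend on $u$, $t$, $\xi$, or the window size $R$ below.

Since $a$ is conserved, $g$ is defined for $\eta\ge\kappa$ at all times. Evaluating (5) at $t=0$ shows that its right side is a bounded harmonic function on that half-plane. The three terms on its left are nonnegative. Hence each is bounded uniformly in $(t,x,z)$, by a constant depending on $u_0$ that we use only qualitatively.

For $R\ge4$ put $\phi_y(x)=\operatorname{sech}((x-y)/R)$, so that $|\phi_y'|\le\phi_y/R$ and $|\phi_y''|\le\phi_y/R^2$. Define
$$
A_yf=\frac1R\int\phi_yf\,dx,\qquad[f]=\sup_yA_y|f| .
$$
Then $[f]\lesssim\sup_x\int_x^{x+1}|f|\lesssim R[f]$. At each time, set
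$$
D=[|u|^2],\qquad\Lambda=\|u\|_{\rm ul},\qquad r_\eta(\xi)=[\rho(\xi+i\eta)]+[\rho(\xi-i\eta)],
$$
$$
B(\xi)=r_\kappa(\xi)+\frac{[g(\xi+i\kappa)]}{\kappa R}.
$$
Note that $\Lambda^2\lesssim RD$. The function $B(t,\xi)$ is lower semicontinuous. It is bounded on bounded time intervals, since $\rho\le d$ for $\sigma=1$ and $\rho\le|\psi_2|^2$ for $\sigma=-1$.

By Lemma 6 and (11),
$$
B(0,\xi)\le b(\xi):=C\sum_kc_k^2\langle\xi-k\rangle^{-2},\qquad\|b\|_1\lesssim1, \tag{13}
$$
where $b$ does not depend on $R$.

Let $P_y(\xi)=y/(\pi(\xi^2+y^2))$ be the Poisson kernel, with $P_0$ the Dirac mass. Convolutions below are in $\xi$.

**Lemma 7 (coercivity).** *At every time and for every $\eta\ge\kappa$,*
$$
r_\eta\le\frac\kappa\eta\,P_{\eta-\kappa}*B,\qquad D\le\frac\kappa{2\pi}\|B\|_1. \tag{14}
$$
*Moreover, with $\eta_*=2\kappa+C_0(1+\Lambda^2)$,*
$$
\|\square_ku\|_\infty^2\lesssim(1+\Lambda^2)R\,(P_{\eta_*-\kappa}*B)(\xi)\qquad\text{if }|\xi-k|\le1, \tag{15}
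$$
$$
\|u\|_{\mathcal M}\lesssim1+R\|B\|_1. \tag{16}
$$

*Proof.* Put
$$
\Delta^\pm=H(\xi\pm i\eta)-P_{\eta-\kappa}*H(\cdot\pm i\kappa).
$$
A bounded superharmonic function dominates the Poisson integral of its boundary values, so $\Delta^\pm\ge0$. The bounded harmonic function (5) equals its Poisson integral, and $g\ge0$. Hence
$$
\Delta^++\Delta^-=P_{\eta-\kappa}*g(\cdot+i\kappa)-g(\xi+i\eta)\le P_{\eta-\kappa}*g(\cdot+i\kappa).
$$
Integrate $\Delta^\pm$ against $\phi_y'/R$ and use $H_x=2(\operatorname{Im}z)\rho$. This gives
$$
2\eta\,A_y\rho(\xi\pm i\eta)\le P_{\eta-\kappa}*\Big(2\kappa\,[\rho(\cdot\pm i\kappa)]+\frac1R[g(\cdot+i\kappa)]\Big)(\xi).
$$
Take suprema in $y$ and add the two signs to obtain the first inequality in (14). For the second, multiply by $\eta^2$, use $P_y\le1/(\pi y)$, and let $\eta\to\infty$.

Lemma 6 applies at height $\eta_*$ at the current time. With (12) it gives $\|\square_ku\|_\infty^2\lesssim\eta_*^2R\,r_{\eta_*}(\xi)$, and (15) follows from (14). Integrate over $|\xi-k|\le1$, sum in $k$, and use $\Lambda^2\lesssim R\|B\|_1$ to obtain (16). ∎

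Put $\gamma=\min(1,\sqrt\rho)$ and
$$
B_1=B+P_\kappa*B,\qquad Z(\xi)=\sum_{\eta\in\{\pm\kappa,\pm2\kappa\}}\big[\,|u|\,(\rho\gamma)(\xi+i\eta)\big].
$$
By (14), $r_\kappa+r_{2\kappa}\le B_1$.

**Lemma 8 (evolution).** *Let $\nu=\sum_{n\ge0}2^{-n}P_{n\kappa}$, a measure of mass $2$. For $t\ge0$,*
$$
B(t)\le\nu*b+C\int_0^t\nu*\Phi(\tau)\,d\tau,\qquad\Phi:=\frac{B_1+Z}R. \tag{17}
$$

*Proof.* Let $N=w$ if $\sigma=1$, and $N=m$ if $\sigma=-1$. In the first case $|\varrho_1|,|\varrho_2|\le\rho\le d$. In the second, $|m|^2\le\min(d,\rho)$. So in both cases (7), (9) and (10) give
$$
|N|\lesssim\gamma,\qquad|w-N|\lesssim\rho\gamma,\qquad|N_x-i\xi N-u|\lesssim|\eta|\gamma+|u|\gamma^2 .
$$
Take $z,\tilde z$ with the same real part $\xi$ and with imaginary parts in $\{\pm\kappa,\pm2\kappa\}$. Use tildes for quantities at $\tilde z$, and put $e=\operatorname{Im}\operatorname{tr}(\tilde N^*N)$. In $e_x$ the terms containing $\xi$ cancel, and the main term is $\operatorname{Im}\operatorname{tr}(u^*(N-\tilde N))$. Therefore
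$$
j-\tilde j=e_x+f,\qquad|e|+|f|\lesssim\rho+\tilde\rho+|u|(\rho\gamma+\tilde\rho\tilde\gamma).
$$
Insert this into (6) and integrate by parts. The time derivatives of
$$
A_{y+2\xi t}\big(\rho(\xi\pm i\kappa)-\rho(\xi\pm2i\kappa)\big)\qquad\text{and}\qquad\frac1{\kappa R}A_{y+2\xi t}\,g(\xi+i\kappa)
$$
are then $O(\Phi(t,\xi))$, uniformly in $y$. Integrate in time, discard the initial value of $\rho(\xi\pm2i\kappa)\ge0$, and take suprema in $y$. This gives
$$
B(t)\le b+r_{2\kappa}(t)+C\int_0^t\Phi\,d\tau\le b+\tfrac12P_\kappa*B(t)+C\int_0^t\Phi\,d\tau .
$$
Since $B(t)$ is bounded, iterating this inequality proves (17). ∎

**Lemma 9 (nonlinear flux).**

*(a) For both signs, $Z\lesssim(1+\Lambda^2)B_1$.*

*(b) If $\sigma=-1$, then $Z\lesssim D+B_1$.*

*(c) If $\sigma=1$, then $Z\lesssim\Lambda\,\mu*B$, where $\mu=\sum_{n\ge0}2^{-n/4}P_{(2^n-1)\kappa}$ is a finite measure.*

*Proof.* Fix $\xi$ and $\eta\in\{\pm\kappa,\pm2\kappa\}$.

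(a) Let $Y=\rho^2/(1+\rho)$. Then $Y\le\rho$, $\rho\gamma^2\le2Y$ and $0\le dY/d\rho\le2\gamma^2$. By (7), $|w|\gamma\le\sqrt2\rho$. So (9) gives $\operatorname{sgn}(\eta)Y_x\le6|u|\rho\gamma$.

Put $\varphi=\operatorname{sech}(x-x_1)$, $I_1=\int\varphi|u|\rho\gamma$ and $I_2=\int\varphi^{1/2}\rho$. Integrating $(\varphi Y)_x$ from $x_0$ gives $\sup\varphi Y\le I_2+6I_1$. Hence
$$
I_1^2\le\int\varphi^{1/2}|u|^2\cdot\int\varphi^{3/2}\rho^2\gamma^2\lesssim\Lambda^2I_2(I_2+I_1),
$$
and so $I_1\lesssim(1+\Lambda^2)I_2$. Now integrate in $x_1$ against $\phi_y$. Since $R\ge4$, the convolutions of $\phi_y$ with $\operatorname{sech}$ and with $\operatorname{sech}^{1/2}$ are both comparable to $\phi_y$. This proves (a).

(b) Averaging the first equation in (9) gives
$$
2|\eta|\,[|w|^2]\le2D^{1/2}[|w|^2]^{1/2}+[\rho]/R .
$$
Thus $[|w|^2]\le D+[\rho]$. For $\sigma=-1$, (7) gives $\rho\le\sqrt d\,|w|$. Now apply Cauchy–Schwarz.

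(c) For $\sigma=1$, $\Pi$ is an orthogonal projection. It satisfies $|Q\Pi|^2=\rho$ and $|\Pi-(1-Q)|^2=2\rho$. Write $U=U_0-\eta Q$, where $U_0$ is skew-Hermitian and independent of $\eta$. By (8), at every height,
$$
|\Pi_x-[U_0,\Pi]|\le4|\eta|\sqrt\rho .
$$
Let $\Pi_n,\rho_n$ be the values at $\xi+i2^n\eta$, and put $\theta_n=|\Pi_n-\Pi_{n+1}|$. The commutator with $U_0$ does not contribute to the derivative of a Hilbert–Schmidt norm. Hence, almost everywhere,
$$
\theta_n\lesssim(\rho_n+\rho_{n+1})^{1/2},\qquad|\partial_x\theta_n|\lesssim2^n(\rho_n+\rho_{n+1})^{1/2}.
$$
On a unit interval $I$ we have $\|\theta\|_\infty^2\le\|\theta\|_2^2+2\|\theta\|_2\|\theta'\|_2$ and $\|\theta\|_4^2\le\|\theta\|_\infty\|\theta\|_2$. Therefore
$$
\|\theta_n\|_{L^4(I)}^2\lesssim2^{n/2}\int_I(\rho_n+\rho_{n+1}).
$$
Since $\rho_n\to0$, the triangle inequality gives $\sqrt{2\rho_0}\le\sum_n\theta_n$. It follows that
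$$
\int_I|u|\rho_0\le\Lambda\|\sqrt{\rho_0}\|_{L^4(I)}^2\lesssim\Lambda\sum_n2^{n/4}\|\theta_n\|_{L^4(I)}^2\lesssim\Lambda\sum_n2^{3n/4}\int_I\rho_n .
$$
Summing over unit intervals with the weight $\phi_y$ gives $Z\lesssim\Lambda\sum_{n\ge0}2^{3n/4}r_{2^n\kappa}$. Now apply (14). ∎

## 5. The a priori bound

**Proposition 10.** *For $c\in\ell^2$ and $T\ge1$ there is $K=K(d,c,T)$ such that every Schwartz solution with $\|\square_ku_0\|_\infty\le c_k$ satisfies $\|u(t)\|_{\mathcal M}\le K$ for $|t|\le T$.*

*If $\sigma=1$, one can take $K\lesssim T^2$, and $D\lesssim1$ on $[-T,T]$ for a window size $R\sim T^2$. If in addition $c_k\le C_1\langle k\rangle^{-1}$, then*
$$
\|\square_ku(t)\|_\infty\lesssim_{C_1}T^{7/2}\langle k\rangle^{-1}\qquad(|t|\le T). \tag{18}
$$

*Proof.* By the symmetry $u\mapsto\overline{u(-t)}$ it suffices to treat $t\ge0$.

We use the following form of Gronwall's inequality. Suppose $\Phi\le\lambda\,\mu'*B$ on $[0,t_0]$, where $\mu'$ is a finite positive measure. Since $B$ is bounded, iterating (17) gives the pointwise bound
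$$
B(t)\le\sum_{n\ge0}\frac{(C\lambda t)^n}{n!}(\nu*\mu')^{*n}*\nu*b\qquad(0\le t\le t_0). \tag{19}
$$

Put $\beta=4\|b\|_1+1$ and $D_0=\kappa\beta$.

*Claim.* There is $R=R(d,c,T)$ such that, for every $t_0\le T$, if $D\le D_0$ on $[0,t_0]$, then $\|B\|_1\le\beta$ on $[0,t_0]$.

*Focusing case.* We have $B_1\lesssim\mu*B$ and $\Lambda\lesssim\sqrt{RD_0}$. By Lemma 9(c), $\Phi\lesssim R^{-1/2}\mu*B$. So (19) gives
$$
\|B(t)\|_1\le2\|b\|_1\exp(CTR^{-1/2}).
$$
The claim holds with $R=C'T^2$ for $C'$ large.

*Defocusing case.* Lemma 9(a), Lemma 9(b) and $\Lambda^2\lesssim RD_0$ give
$$
\Phi\lesssim R^{-1}B_1+\min(R^{-1},B_1). \tag{20}
$$
In particular $\Phi\lesssim B_1$. By (19), $B_1(t)\le W$ on $[0,t_0]$ for some $W\in L^1(\mathbb R)$ that depends only on $d,c,T$, and not on $R$. Insert this into (20) and (17):
$$
\|B(t)\|_1\le2\|b\|_1+CT\int\big(R^{-1}W+\min(R^{-1},W)\big)\,d\xi .
$$
By dominated convergence the integral tends to $0$ as $R\to\infty$. This proves the claim.

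Fix such an $R$. The function $D(t)$ is continuous, and $D(0)<D_0$ by (13) and (14). By the claim and (14), the hypothesis $D\le D_0$ on $[0,t_0]$ improves to $D\le D_0/2\pi$. Hence $D\le D_0$ and $\|B\|_1\le\beta$ on all of $[0,T]$. Now (16) gives $\|u(t)\|_{\mathcal M}\lesssim R$.

It remains to prove (18). We now know that $\Lambda^2\lesssim T^2$ on $[0,T]$. Apply Section 4 again with the larger window $R=4T^3$. Lemma 9(a) gives $\Phi\lesssim T^{-1}B_1$. The hypothesis on $c$ gives $b\lesssim\langle\xi\rangle^{-2}$. Also
$$
P_y*\langle\cdot\rangle^{-2}=\pi P_{1+y}\le(1+y)\langle\cdot\rangle^{-2}.
$$
So convolution with $P_\kappa$ and with $\nu$ is bounded in the norm $\sup_\xi\langle\xi\rangle^2|f(\xi)|$. By (19), $B(t,\xi)\lesssim\langle\xi\rangle^{-2}$ on $[0,T]$. Finally (15) gives
$$
\|\square_ku\|_\infty^2\lesssim(1+\Lambda^2)^2R\,\langle k\rangle^{-2}\lesssim T^7\langle k\rangle^{-2}.\qquad\blacksquare
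$$

## 6. Proofs of the theorems

**Proof of Theorem 1.** Let $u_0\in\mathcal M$ and $T\ge1$. Take a Schwartz function $\vartheta$ with $\vartheta(0)=1$ and spectrum in $[-1,1]$. For $0<\varepsilon\le1$ put
$$
u_0^n=\sum_{|k|\le n}\square_ku_0,\qquad u_0^{n,\varepsilon}(x)=\vartheta(\varepsilon x)u_0^n(x).
$$
The functions $u_0^{n,\varepsilon}$ are Schwartz, and they have a common envelope:
$$
\|\square_ku_0^{n,\varepsilon}\|_\infty\le c_k:=C\sum_{|l-k|\le3}\|\square_lu_0\|_\infty .
$$
By Proposition 10, their solutions are bounded in $\mathcal M$ on $[-T,T]$ by a constant $K$ independent of $n$ and $\varepsilon$.

Fix $n$. The data are bounded in every $M^{\infty,1}_s$, uniformly in $\varepsilon$. By Proposition 5 and equation (1), every space-time derivative of $u^{n,\varepsilon}$ is bounded on $[-T,T]\times\mathbb R$, uniformly in $\varepsilon$. By Arzelà–Ascoli, a subsequence converges locally as $\varepsilon\to0$ to a classical solution $u^n$ with datum $u_0^n$ and with all derivatives bounded. Each $\square_ku^{n,\varepsilon}$ converges pointwise, so $\|u^n(t)\|_{\mathcal M}\le K$ by Fatou's lemma.

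Now $u_0^n\to u_0$ in $\mathcal M$. By Proposition 5, the sequence $S(-t)u^n$ is Cauchy in $X_{\mathcal M}([-T,T])$. By (2), its limit gives a solution $u$ with datum $u_0$ and $\|u(t)\|_{\mathcal M}\le K$. Since $T$ is arbitrary and solutions are unique, $u$ is global.

Iterating the local Lipschitz estimate shows that all data in a small $\mathcal M$-neighbourhood of $u_0$ have solutions bounded by $K+1$ on $[-T,T]$. Parts 2 and 3 of Proposition 5 give the remaining assertions. ∎

**Proof of Theorem 2.** Take $T=1+|t|$. The envelope above satisfies $\|c\|_2\lesssim\|u_0\|_{\mathcal M}$. The focusing bounds of Proposition 10 pass through both limits, by Fatou's lemma and (11). This proves (a) for one window size $R\sim T^2$. The other sizes $R\ge T^2$ follow by covering.

For (b), we have $c_k\lesssim\langle k\rangle^{-1}\|u_0\|_{M^{\infty,2}_1}$, so (18) holds for $u$. Proposition 5 with $K\lesssim T^2$ gives $\|u(t)\|_{M^{\infty,2}_1}\le L:=e^{CT^9}$. By Cauchy–Schwarz, $\sum_{|k|>L^2}\|\square_ku(t)\|_\infty\lesssim1$. By (18),
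$$
\sum_{|k|\le L^2}\|\square_ku(t)\|_\infty\lesssim T^{7/2}\log L\lesssim T^{13}.
$$
Adding the two sums proves (b). ∎

## References

[AM] G. Ariznabarreta, M. Mañas, *Matrix orthogonal Laurent polynomials on the unit circle and Toda type integrable systems*, Adv. Math. 264 (2014).

[Bo] J. Bourgain, *Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I*, Geom. Funct. Anal. 3 (1993).

[CHKP] L. Chaichenets, D. Hundertmark, P. Kunstmann, N. Pattakos, *Knocking out teeth in one-dimensional periodic NLS*, arXiv:1808.03055.

[Ch] M. Christ, *Power series solution of a nonlinear Schrödinger equation*, in Ann. of Math. Stud. 163 (2007).

[DSS] B. Dodson, A. Soffer, T. Spencer, *The nonlinear Schrödinger equation on Z and R with bounded initial data: examples and conjectures*, J. Stat. Phys. 180 (2020).

[Gu] M. Gubinelli, *Rough solutions for the periodic Korteweg–de Vries equation*, Commun. Pure Appl. Anal. 11 (2012).

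[GKO] Z. Guo, S. Kwon, T. Oh, *Poincaré–Dulac normal form reduction for unconditional well-posedness of the periodic cubic NLS*, Comm. Math. Phys. 322 (2013).

[HKV] B. Harrop-Griffiths, R. Killip, M. Vişan, *Sharp well-posedness for the cubic NLS and mKdV in $H^s(\mathbb R)$*, Forum Math. Pi 12 (2024).

[KVZ] R. Killip, M. Vişan, X. Zhang, *Low regularity conservation laws for integrable PDE*, Geom. Funct. Anal. 28 (2018).

[K1] F. Klaus, *Wellposedness of NLS in modulation spaces*, arXiv:2204.04957.

[K2] F. Klaus, *Global well-posedness of defocusing cubic NLS in $M^{\infty,1}(\mathbb R)$*, arXiv:2609.29147.

[KK] F. Klaus, P. Kunstmann, *Global wellposedness of NLS in $H^1(\mathbb R)+H^s(\mathbb T)$*, J. Math. Anal. Appl. 514 (2022).

[KWXZ] S. Kotani, Y. Wang, J. Xu, S. Zhang, *Global flows for the cubic nonlinear Schrödinger equation without decay assumptions*, arXiv:2609.23324.

[Mo] L. Molinet, *On ill-posedness for the one-dimensional periodic cubic Schrödinger equation*, Math. Res. Lett. 16 (2009).

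[OW] T. Oh, Y. Wang, *Global well-posedness of the one-dimensional cubic nonlinear Schrödinger equation in almost critical spaces*, arXiv:1806.08761.

[Sc] R. Schippa, *On smoothing estimates in modulation spaces and the nonlinear Schrödinger equation with slowly decaying initial data*, J. Funct. Anal. 282 (2022).

[Ts] Y. Tsutsumi, *$L^2$-solutions for nonlinear Schrödinger equations and nonlinear groups*, Funkcial. Ekvac. 30 (1987).
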